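\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem*{main}{Main Theorem}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\Df}{\mathrm{DIFF}}
\newcommand{\met}{\mathrm{MET}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\mc}{\mathcal}
\newcommand{\mr}{\mathrm}
\newcommand{\M}{\mathcal{M}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\Rmo}{\mathrm{Rm}^{\circ}}
\DeclareMathOperator{\Rc}{Rc}

\begin{document}

\title{Sphere Bundles with Fiberwise Nonnegative Isotropic Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a smooth $\bS^n$-bundle, $n\geq4$, carries a fiberwise metric of
nonnegative isotropic curvature if and only if its structure group reduces to
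$\mr O(n+1)$. The analogous statement holds for all spherical space forms.
Earlier results of this kind assume strict $1/4$-pinching. The proof uses Ricci
flow through singularities to build a $\Df(\bS^n)$-equivariant retraction from
the metrics of nonnegative isotropic curvature onto the round metrics.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction and statement of results}

A Riemannian manifold of dimension $n\geq4$ has \emph{nonnegative isotropic
curvature} if
\[
R_{1313}+R_{1414}+R_{2323}+R_{2424}-2R_{1234}\geq0
\]
for all orthonormal four-frames. It has \emph{positive isotropic curvature}
(\textsc{pic}) if the inequality is always strict. Pointwise weak
$1/4$-pinching implies the first condition, and so does a nonnegative curvature
operator \cite{MM}. The second condition is preserved by connected sums
\cite{MW}, so a \textsc{pic} sphere may contain any number of thin necks.

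Farrell, Gang, Knopf, and Ontaneda \cite{FGKO} proved that a smooth sphere
bundle over a locally compact space is linear if its fibers carry a continuous
family of metrics with sectional curvatures in $(1/4,1]$. Corro, Garcia,
G\"unther, and Korda\ss\ \cite{CGGK} treated strict pointwise pinching, with real
projective spaces as fibers, and other space forms under additional hypotheses.
Both papers depend on the smooth convergence of normalized Ricci flow to a round
metric \cite{BS}. That convergence fails once necks can pinch. We show that the
conclusion survives.

\begin{main}
Let $M$ be a closed connected manifold whose universal cover is diffeomorphic to
$\bS^n$, $n\geq4$. Let $E\to X$ be a smooth $M$-bundle over any topological
space, equipped with a fiberwise metric of nonnegative isotropic curvature.
Then $E$ has a fiberwise metric of constant curvature $1$. If $X$ is connected,
then $E$ is equivalent to a bundle with fiber a spherical space form $F$ and
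structure group $\mr{Isom}(F)$.

In particular, a smooth $\bS^n$-bundle admits a fiberwise metric of nonnegative
isotropic curvature if and only if it is equivalent to an $\mr O(n+1)$-bundle.
\end{main}

\begin{remark}
For $n\leq3$, smooth $\bS^n$-bundles are linear with no curvature assumption
\cite{Smale,Hatcher}. For $n\geq4$, we take as given the existence, uniqueness,
and stability of singular Ricci flows with \textsc{pic}. The precise statement
and its sources are in Section~\ref{Known}. In dimensions $5\leq n\leq11$, it
rests on curvature pinching estimates that are so far available as preprints
\cite{Chen,Cho,BT}.
\end{remark}

The proof has two steps. First we run Ricci flow through singularities until the
manifold disappears, and replace the metric at points of high curvature by one
that is exactly conformally flat. Then we go backward in time and build a
conformally flat structure on each of a sequence of time slices. At time zero,
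Kuiper's theorem turns this structure into a round metric.

This plan comes from the work of Bamler and Kleiner in dimension three
\cite{BK19}. The rounding of the high-curvature region, the backward induction
through conformally flat metrics, and the special treatment of disks at the tips
of caps are their ideas. Haslhofer \cite{Has} suggested that their arguments
should extend to \textsc{pic}, and should show that moduli spaces of \textsc{pic}
metrics are contractible or empty. We do not prove that statement. For the bundle
problem one need not keep track of curvature during the induction. This lets us
replace the partial homotopies of \cite{BK19} by an explicit recursion that
commutes with diffeomorphisms, and hence to handle arbitrary bases and all space
forms at once.

\begin{remark}
Nonlinear sphere bundles are plentiful; see \cite{FH} for large odd $n$ and
\cite{Wat} for $n=4$. None of them admits a fiberwise metric of nonnegative
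isotropic curvature. By contrast, there are nonlinear sphere bundles with
fiberwise positive Ricci curvature \cite{BWW}.
\end{remark}

\part{Topology}

\section{Notations and definitions}

The group $\Df(M)$ of diffeomorphisms and the space $\met(M)$ of metrics carry
the smooth topology. We use the terminology of \cite{FGKO}. Thus a \emph{smooth
$M$-bundle} has continuous transition functions with values in $\Df(M)$. A
\emph{fiberwise metric} is given in each bundle chart by a continuous map to
$\met(M)$, and an \emph{equivalence} is given in charts by continuous maps to the
diffeomorphisms between the fibers.

Fix $n\geq4$. We write
\[
\met^{\mr{round}}(\bS^n)\subset\mc P\subset\met^{\mr{iso}\geq0}(\bS^n)
\]
for the metrics of constant curvature $1$, of positive isotropic curvature, and
of nonnegative isotropic curvature, respectively. The standard round metric is
$g_{\mr{st}}$. The conformal class of a metric $k$ is $[k]$. A conformal
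structure is \emph{flat} if it is locally conformally Euclidean. Since $n\geq4$,
this means that its Weyl tensor vanishes.

\section{Ricci flow and a retraction onto the round metrics}

We use the following elementary fact.

\begin{lemma}[{\cite[Lemma 1]{FGKO}}]\label{Frames}
One can choose isometries $\phi_h:(\bS^n,h)\to(\bS^n,g_{\mr{st}})$ that depend
continuously on $h\in\met^{\mr{round}}(\bS^n)$.
\end{lemma}

The Main Theorem is a consequence of the next result, whose proof occupies
Part~\ref{Analysis}.

\begin{theorem}\label{Retraction}
There is a continuous retraction
\[
\Theta:\met^{\mr{iso}\geq0}(\bS^n)\longrightarrow\met^{\mr{round}}(\bS^n)
\]
such that $\Theta(\psi^*g)=\psi^*\Theta(g)$ for all $\psi\in\Df(\bS^n)$.
\end{theorem}

\begin{remark}
Two other consequences are immediate. The space
$\met^{\mr{round}}(\bS^n)\cong\Df(\bS^n)/\mr O(n+1)$ is a retract of $\mc P$, so
its homotopy and homology groups inject into those of $\mc P$. Also, a smooth
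group action on $\bS^n$ that preserves a metric $g$ of nonnegative isotropic
curvature preserves $\Theta(g)$, and so is smoothly conjugate to an orthogonal
action.
\end{remark}

\section{Proof of the Main Theorem}

\begin{proof}[Proof of the Main Theorem]
Fix a covering $\bS^n\to M$ with deck group $\Gamma\subset\Df(\bS^n)$. If $g$ is a
metric of nonnegative isotropic curvature on $M$, with lift $\tilde g$, then
$\Theta(\tilde g)$ is $\Gamma$-invariant. It descends to a metric $\Theta_M(g)$
of curvature $1$. The map $\Theta_M$ is continuous. It is $\Df(M)$-equivariant,
because diffeomorphisms of $M$ lift to $\bS^n$. So applying $\Theta_M$ in bundle
charts gives a well-defined fiberwise metric $\{h_x\}_{x\in X}$ of curvature $1$.

Now work in a chart near $x_0\in X$, and put $\phi_x=\phi_{\tilde h_x}$. The
homomorphisms
\[
\pi_x:\Gamma\to\mr O(n+1),\qquad\pi_x(\gamma)=\phi_x\circ\gamma\circ\phi_x^{-1},
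\]
depend continuously on $x$. The matrix
$L_x=\sum_{\gamma\in\Gamma}\pi_{x_0}(\gamma)\pi_x(\gamma)^{-1}$ is invertible for
$x$ near $x_0$, and satisfies $L_x\pi_x(\gamma)=\pi_{x_0}(\gamma)L_x$. The
orthogonal matrix $A_x=L_x(L_x^{\top}L_x)^{-1/2}$ satisfies the same relation.
Hence $A_x\circ\phi_x$ descends to an isometry
\[
(M,h_x)\longrightarrow\bS^n/\pi_{x_0}(\Gamma)
\]
that depends continuously on $x$. Thus the isometry type $F$ of the fiber is
locally constant. Where it is constant, these isometries form an atlas with
transition functions in $\mr{Isom}(F)$. If $M=\bS^n$, then $F$ is always the unit
sphere. Conversely, an $\mr O(n+1)$-bundle carries the fiberwise metric
$g_{\mr{st}}$.
\end{proof}

\part{Analysis}\label{Analysis}

\section{Outline of the argument}

\subsection{Known results}\label{Known}
A \emph{$\kappa$-solution} is a complete nonflat ancient Ricci flow of bounded
curvature that is $\kappa$-noncollapsed, uniformly \textsc{pic}, and weakly
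\textsc{pic2}. By \cite{BN,BDNS}, a simply connected $\kappa$-solution is, up to
scaling, the round sphere, the cylinder $\R\times\bS^{n-1}$, the Bryant soliton,
or Perelman's oval. We call time slices of these four flows \emph{models}. They
are $\mr O(n)$-invariant and have nonnegative sectional curvature. Their scalar
curvature satisfies $R>0$ and, by the Harnack inequality \cite{B09},
$\partial_tR\geq0$. The set $\mc K$ of pointed models with $R=1$ at the base
point is compact under smooth pointed convergence \cite{CZ,B19}, and the
$\mr O(n)$-actions subconverge along with the metrics.

A \emph{Ricci flow spacetime} is an $(n+1)$-manifold $\M$ with a submersion
$\ft:\M\to[0,\infty)$ such that $\partial\M=\ft^{-1}(0)$, a vector field
$\partial_t$ with $\partial_t\ft=1$, and a metric $g$ on the slices
$\M_t=\ft^{-1}(t)$ with $\mc L_{\partial_t}g=-2\Rc$. Put $\rho=R^{-1/2}$. A point
$y$ has an \emph{$\ve$-canonical neighborhood} if its slice, pointed at $y$ and
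rescaled by $R(y)$, is $\ve$-close in $C^{\lfloor1/\ve\rfloor}$ to an element of
$\mc K$ on the ball of radius $1/\ve$.

\begin{theorem}[Singular Ricci flow]\label{Flow}
Each $g\in\mc P$ is the initial metric of a Ricci flow spacetime $\M^g$ with the
following properties.
\begin{enumerate}
\item[(a)] One has $R>0$, the sets $\{R\leq C\}$ are compact, and $\M^g_t$ is
empty for $t>n/(2\min R_g)$.
\item[(b)] For each $\ve>0$ there is $r>0$, locally uniform in $g$, such that all
points with $\rho\leq r$ have $\ve$-canonical neighborhoods.
\item[(c)] Every isometry $(\bS^n,g)\to(\bS^n,g')$ extends uniquely to an
isomorphism $\M^g\to\M^{g'}$.
\item[(d)] If $g_i\to g$ in $\mc P$, there are time-preserving open embeddings
$\Phi_i:U_i\to\M^{g_i}$, equal to the identity at time zero, where each compact
subset of $\M^g$ lies in $U_i$ for large $i$. The pullbacks of the metrics and
time vector fields converge smoothly on compact sets to those of $\M^g$.
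\end{enumerate}
\end{theorem}

Here are the sources. Ricci flow with surgery for \textsc{pic} was constructed in
\cite{Ham,CZ} for $n=4$ and in \cite{B19} for $n\geq12$. The restriction in
\cite{B19} comes only from the pinching estimate, which was extended to $n\geq9$
in \cite{Chen}, to $n=8$ in \cite{Cho}, and to all $n\geq5$ by Brendle and
Tsiamis \cite{BT}. The spacetime $\M^g$ is the Kleiner--Lott limit \cite{KL} as
the surgery parameter tends to zero. This passage to the limit does not depend on
the dimension; it is recorded for $n=4$ and $n\geq12$ in
\cite[Corollary 1.2 and the remark after it]{Has} and \cite[\S6]{Li}. Parts (c)
and (d) are \cite[Theorems 1.1 and 1.3]{Has}, which extend \cite{BK22} to all
$n\geq4$.

We comment on two features of (b). First, the initial metric enters the a priori
estimates only through a lower bound for the volumes of unit balls and a compact
subset of the interior of the \textsc{pic} cone containing its curvature tensors.
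This is why $r$ is locally uniform. Second, quotients of models do not occur.
Indeed, the slices of a flow with surgery starting on $\bS^n$ are unions of
closed simply connected \textsc{pic} manifolds. These contain no quotient necks,
whose cross-sections would be incompressible \cite{Ham,B19}. By van Kampen's
theorem, they contain no copy of $\R P^n$ minus a ball.

We call a construction on the spacetimes $\M^g$ \emph{natural} if it commutes
with the isomorphisms in (c). We call it \emph{continuous} if its pullbacks by
the maps $\Phi_i$ in (d) converge smoothly on compact sets. On the initial slice,
these notions are ordinary equivariance and continuity.

\subsection{The first step}
Let $\mc P_\ve\subset\mc P$ be the set of metrics for which all points of $\M^g$
with $\rho\leq10$ have $\ve$-canonical neighborhoods. We begin by moving every
metric into this set.

\begin{lemma}\label{Normalize}
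For each $\ve>0$ there is a continuous equivariant map
$\nu:\met^{\mr{iso}\geq0}(\bS^n)\to\mc P_\ve$ that sends each round metric to a
multiple of itself.
\end{lemma}

\begin{proof}
Let $g(t)$ be the smooth Ricci flow starting at
$g\in\met^{\mr{iso}\geq0}(\bS^n)$. We claim that $g(t)\in\mc P$ for $t>0$.
Nonnegative isotropic curvature is preserved \cite{Ham,BS,Ng}, and for $t>0$ the
set of four-frames with zero isotropic curvature is invariant under parallel
transport \cite{BS2}. Every metric on $\bS^n$ has holonomy $\mr{SO}(n)$. This
follows from the theorems of de Rham and Berger, since a symmetric metric on a
sphere is round, and the other groups on Berger's list force cohomology in an
intermediate degree. So if one isotropic curvature of $g(t)$ vanishes, averaging
over $\mr{SO}(n)$ gives $R\equiv0$. Then $\Rc\equiv0$ by the strong maximum
principle. All isotropic curvatures vanish, being nonnegative with mean zero, so
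the Weyl tensor vanishes too. Thus $g(t)$ is flat, which is impossible.

The quotient $\met(\bS^n)/\Df(\bS^n)$ is metrizable \cite{Fis}, and the
projection to it is open. So, by a partition of unity, an invariant function on
an invariant set of metrics that is locally bounded below by positive constants
dominates a positive continuous invariant function. Apply this first to the
existence time of the flow, to get a continuous equivariant map
$g\mapsto g(t(g))\in\mc P$. Apply it next to the supremum of the scales $r$ in
Theorem~\ref{Flow}(b), to get a continuous invariant function $r$ on $\mc P$ with
$100\,r(g)^{-2}g\in\mc P_\ve$. Let $\nu$ be the composite of these two maps.
\end{proof}

\subsection{The second step}
For $g\in\mc P_\ve$, we construct a scale function $\sigma$ comparable to $\rho$,
and a conformally flat metric $k$ on the region where $\sigma$ is small. We then
seek flat conformal structures on whole slices that equal $[k]$ on the
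\emph{thin part} $\{\sigma<1\}$. Given one at time $t$, we transport it to time
$t-\tau$ and fill in the thin part with $[k]$.

This works wherever the thin part shrinks in backward time, which is everywhere
except near the tips of caps. Near a tip, the troublesome region is a ball, and a
flat structure can be made standard on a ball in a canonical way.

\section{Conformal structures on a sequence of time slices}\label{Induction}

The goal of this section is the following result.

\begin{theorem}\label{Conformal}
For some $\ve=\ve(n)>0$, there is a continuous equivariant map $g\mapsto c(g)$
from $\mc P_\ve$ to the flat conformal structures on $\bS^n$. If $g$ has constant
curvature, then $c(g)=[g]$.
\end{theorem}

We adapt some terminology from \cite[\S5]{BK19}. A \emph{spherical structure} on
an open subset of $\M$ consists of three things: a closed set of \emph{tips},
which is a union of smooth curves transverse to the slices; a smooth foliation of
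its complement by $(n-1)$-spheres, called \emph{leaves}, each lying in a slice;
and a smooth family $q$ of metrics of curvature $1$ on the leaves. Near a leaf,
the structure is a product $B\times\bS^{n-1}$, with $\dim B=2$ and $q$ standard.

A vector field is \emph{adapted} if, away from the tips, its local flow maps
leaves isometrically to leaves. In a product chart, this says that its
restriction to each leaf is the sum of a vector tangent to $B$ and a Killing
field. So adaptedness can be checked one leaf at a time, and along one leaf the
adapted fields form a finite-dimensional vector space.

A conformal structure on a slice is \emph{compatible} if, away from the tips, it
has a representative that induces $q$ on the leaves and whose unit normal fields
are adapted. We need three observations.
\begin{enumerate}
\item[(C1)] Compatibility can be checked one leaf at a time.
\item[(C2)] It is preserved by the flow of an adapted field $T$ with $T\ft=1$.
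\item[(C3)] A compatible structure is flat. Indeed, flowing along the unit normal
puts the representative in the form $ds^2+q$. At the tips, the Weyl tensor
vanishes by continuity.
\end{enumerate}

Let $B_s$ be the open Euclidean $n$-ball of radius $s$ about the origin.

\begin{lemma}\label{Rounding}
There are positive constants $\ve,\delta,\beta,C$, and $\gamma\leq1/10$,
depending only on $n$, such that for $g\in\mc P_\ve$ the spacetime $\M^g$ carries
the following smooth, natural, and continuous data:
\begin{itemize}
\item a function $\sigma$ with $\rho/2\leq\sigma\leq2\rho$, and a vector field $T$
with $T\ft=1$;
\item on $U=\{\sigma<3\}$, a metric $k$ on the slices, and a function $e\geq0$
that is locally constant on each slice;
\item on $U\cap\{e>3\delta\}$, a spherical structure;
\item for each tip $p$ with $e(p)>7\delta$ and $\sigma(p)<2$, an embedding
$\zeta_p$ of $\bar B_3\subset T_p\M_{\ft(p)}$ into $U\cap\M_{\ft(p)}$, with
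$\zeta_p(0)=p$.
\end{itemize}
They have these properties.
\begin{enumerate}
\item[(R1)] If $y\in U$ and $e(y)<6\delta$, then the component of the slice
through $y$ is closed, $\sigma$ is constant on it, and $k$ is round on it.
\item[(R2)] On $U\cap\{e>3\delta\}$, the function $\sigma$ is constant on leaves,
$[k]$ is compatible, and $T$ is adapted and tangent to the curves of tips.
\item[(R3)] The images of the $\zeta_p$ are disjoint, and $\zeta_p^*[k]$ is
Euclidean. The function $\sigma(\zeta_p(z))$ is a strictly increasing function of
$|z|$, and is at least $(1+4\gamma)\sigma(p)$ for $|z|\geq1$.
\item[(R4)] On $U$, one has $|T\sigma^2|+\sigma^2|Te|\leq C$. Call $y$
\emph{exceptional} if $y\in\zeta_p(B_1)$ and $\sigma(y)<(1+\gamma)\sigma(p)$ for
some tip $p$ with $e(p)>10\delta$. Then $T\sigma^2\leq-\beta$ at all
nonexceptional points with $\sigma<2$.
\item[(R5)] If $g$ has constant curvature, then $T=\partial_t$, $e=0$, and
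$[k]=[g]$.
\end{enumerate}
\end{lemma}

The proof is given in Sections~\ref{Models} and \ref{ProofRounding}. Note that
$[k]$ is flat on all of $U$, by (R1), (R2), and (C3).

\begin{lemma}\label{Ball}
Let $\mc C$ be the space of flat conformal structures on $\bar B_3$. There is a
continuous $\mr O(n)$-equivariant homotopy $H_\omega:\mc C\to\mc C$,
$0\leq\omega\leq1$, such that:
\begin{enumerate}
\item[(i)] $H_0c=c$, and $H_\omega c=c$ outside $B_2$;
\item[(ii)] $H_1c$ is Euclidean on $B_1$;
\item[(iii)] if $c$ is Euclidean on $B_s$, where $0<s\leq1$, then so is
$H_\omega c$.
\end{enumerate}
\end{lemma}

Here ``Euclidean'' means equal to the standard conformal structure. The proof is
given in Section~\ref{ProofBall}.

\begin{proof}[Proof of Theorem~\ref{Conformal}]
Let $F_s$ be the flow of $T$, and put $\kappa=1+\gamma/10$. By (R4), there is
$\tau=\tau(n)>0$ such that on any trajectory segment of duration at most $\tau$
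that meets $\{1/2\leq\sigma\leq2\}$,
\begin{equation}\label{Slow}
\text{$\sigma$ varies by a factor of at most $\kappa$, and $e$ varies by less
than $\delta$.}
\end{equation}
Since $\{\sigma\geq1/4\}$ is compact, $F_s$ is defined on $\{\sigma\geq1/2\}$ for
$0\leq s\leq\tau$. Fix $\eta>0$ with $\eta\leq\gamma/20$ and $5\eta<\beta\tau$,
and put $t_j=j\tau$.

We construct, by descending induction on $j$, a flat conformal structure $c_j$ on
$\M_{t_j}$ such that
\begin{equation}\label{Hyp}
c_j=[k]\quad\text{on}\quad\M_{t_j}\cap\{\sigma<1\}.
\end{equation}
For large $j$ the slice is empty, and there is nothing to do. Suppose that $c_j$
is given, where $j\geq1$.

\smallskip\noindent\emph{Straightening at the tips.}
Fix a continuous function $\omega(e,\sigma)\in[0,1]$ such that
\begin{align*}
\omega&=1&&\text{if $e\geq9\delta$ and $(1+2\gamma)^{-1}\leq\sigma\leq1+\gamma$},\\
\omega&=0&&\text{unless $e>8\delta$ and $(1+3\gamma)^{-1}<\sigma<1+2\gamma$}.
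\end{align*}
For each tip $p\in\M_{t_j}$ with $\omega(p):=\omega(e(p),\sigma(p))>0$, replace
$\zeta_p^*c_j$ by $H_{\omega(p)}(\zeta_p^*c_j)$. By equivariance, this does not
involve a choice of frame at $p$. There are finitely many such tips, and the
result is a flat structure $c_j^+$ on $\M_{t_j}$.

For these tips, (R3) gives $\sigma>1$ where $|z|\geq1$. So
$\zeta_p^{-1}\{\sigma<1\}$ is either empty or a ball $B_s$ with $s\leq1$. By
Lemma~\ref{Ball}, we have $c_j^+=[k]$ on the open subset
\[
A=\{\sigma<1\}\cup\bigcup_{\omega(p)=1}\zeta_p(B_1)
\]
of $\M_{t_j}$.

\smallskip\noindent\emph{Claim. If $y\in\M_{t_{j-1}}$ and
$1\leq\sigma(y)\leq1+2\eta$, then $F_\tau(y)\in A$.}

Put $y_s=F_s(y)$. If no $y_s$ is exceptional, then (R4) gives
$\sigma^2(y_\tau)\leq(1+2\eta)^2-\beta\tau<1$.

Otherwise, some $y_{s_0}$ is exceptional, with tip $p_{s_0}$. Let $p_s$ be the
trajectory of this tip for $s_0\leq s\leq\tau$. We have
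$\kappa^{-1}\leq\sigma(y_{s_0})\leq\kappa^2$ and
$\sigma(p_{s_0})\leq\sigma(y_{s_0})<(1+\gamma)\sigma(p_{s_0})$. By (R2) and
\eqref{Slow}, each $p_s$ is a tip with $e(p_s)>9\delta$, and
\[
\frac{1}{\kappa^2(1+\gamma)}\leq\sigma(p_s)\leq\kappa^3,\qquad
\frac{\sigma(y_s)}{\sigma(p_s)}<\kappa^2(1+\gamma).
\]
Now $\kappa^2(1+\gamma)<1+2\gamma$ and $\kappa^3<1+\gamma$. So the first estimate
gives $\omega(p_\tau)=1$. By (R3), the second shows that $y_s$ never reaches
$\zeta_{p_s}(\partial B_1)$. Hence $y_\tau\in\zeta_{p_\tau}(B_1)\subset A$, which
proves the claim.

\smallskip\noindent\emph{Transport to the earlier slice.}
Fix a smooth function $\lambda:\R\to[0,\tau]$ that equals $0$ on $(-\infty,1]$
and $\tau$ on $[1+\eta,\infty)$. For $y\in\M_{t_{j-1}}$, define
\begin{equation}\label{Recursion}
c_{j-1}(y)=
\begin{cases}
[k](y)&\text{if }\sigma(y)<1,\\
\big(F_s^*[k]\big)(y)\big|_{s=\lambda(\sigma(y))}&\text{if }1/2<\sigma(y)<1+2\eta,\\
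\big(F_\tau^*c_j^+\big)(y)&\text{if }\sigma(y)>1+\eta.
\end{cases}
\end{equation}
In the middle line, the pullback is taken with $s$ fixed, and the value of $s$ is
substituted afterward. The first two lines agree on their overlap, and by the
claim so do the last two. So $c_{j-1}$ is a smooth conformal structure satisfying
\eqref{Hyp}.

Only the middle line needs to be checked for flatness. Suppose that
$e(y)<5\delta$. Then $\sigma$, and hence $s$, is constant on the component of
$y$. By \eqref{Slow} and (R1), $c_{j-1}$ is there the pullback of a round
structure by a single map $F_s$. Suppose instead that $e(y)>4\delta$. Then the
trajectories near $y$ stay in $U\cap\{e>3\delta\}$. By (R2) and (C2), each
$F_s^*[k]$ is compatible. Since $s$ is constant on each leaf, $c_{j-1}$ is
compatible by (C1), and so flat by (C3). This completes the induction.

\smallskip
Put $c(g)=c_0$. The constants $\tau,\eta$ and the functions $\omega,\lambda$ do
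not depend on $g$, so the construction is natural. Suppose that $g_i\to g$. By
Theorem~\ref{Flow}(a), all the inductions can be started at one index. If the
structures $c_j$ converge, then so do the $c_j^+$, because the tips, charts, and
weights converge, $H$ is continuous, and $H_0$ is the identity. The flows $F_s$
converge on compact subsets of $\{\sigma>1/2\}$. So the structures $c_{j-1}$
converge by \eqref{Recursion}. Hence $c(g_i)\to c(g)$.

Finally, if $g$ has constant curvature, then $\M^g$ is a shrinking sphere, and
(R5) gives $c_j=[g]$ for all $j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Retraction}]
Given $g$, let $c=c(\nu(g))$. By Kuiper's theorem \cite{Kui}, the developing map
of $c$ is a conformal diffeomorphism onto $(\bS^n,[g_{\mr{st}}])$. It is found by
integrating a flat Cartan connection along paths. So, once normalized by its
$2$-jet at a point, it depends continuously on $c$.

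We select a round metric in $c$ by the conformal barycenter construction
\cite{DE}. The developing map identifies the round metrics in $c$ with
\[
h_z=\Big(\frac{1-|z|^2}{|z-x|^2}\Big)^2g_{\mr{st}},\qquad z\in\R^{n+1},\quad|z|<1.
\]
Up to an additive constant, the function
\[
z\longmapsto\int_{\bS^n}\log\frac{d\mu_g}{d\mu_{h_z}}\,d\mu_g
\]
is a positive multiple of an average of Busemann functions of hyperbolic space,
taken with respect to a smooth positive measure. So it is proper and has positive
definite hyperbolic Hessian. Let $\Theta(g)$ be the unique minimizing round
metric. It depends continuously and equivariantly on $g$. If $g$ is round, then
$c=[g]$, and Jensen's inequality gives $\Theta(g)=g$.
\end{proof}

\section{Estimates for the models}\label{Models}

Write a model as $ds^2+\vp(s)^2g_{\bS^{n-1}}$, and call the zeros of $\vp$ its
\emph{poles}. Its sectional curvatures are $K_0=-\vp_{ss}/\vp$ and
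$K_1=(1-\vp_s^2)/\vp^2$, and
\[
R=(n-1)\big(2K_0+(n-2)K_1\big).
\]

\begin{lemma}\label{Nondegenerate}
On a model that is not a round sphere, $K_1>K_0$ away from the poles, and the
Hessian of $R$ is negative definite at each pole.
\end{lemma}

\begin{proof}
By \cite{AK}, the scale-invariant quantity $a=\vp^2(K_1-K_0)$ satisfies
\[
a_t=a_{ss}+(n-5)\frac{\vp_s}{\vp}a_s-4(n-2)\frac{\vp_s^2}{\vp^2}a.
\]
Its value at the base point attains a minimum on $\mc K$. If this minimum were
negative, the strong maximum principle would make $a$ a negative constant on some
model. But $a=0$ at a pole, and $a=1$ on the cylinder. Hence $a\geq0$.

The function $u=a/\vp^4$ is smooth across the poles, since $K_1-K_0$ is smooth,
invariant, and zero there. Using $\vp_t=\vp_{ss}-(n-2)\vp K_1$, we find that
\[
u_t=u_{ss}+(n+3)\frac{\vp_s}{\vp}u_s+4(n-2)K_1u.
\]
The derivative terms on the right form the Laplacian of the smooth metric
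$ds^2+\vp^2g_{\bS^{n+3}}$. So by the strong maximum principle, either $u\equiv0$
and the model is round, or $u>0$ everywhere, including the poles. Finally, the
identity $(K_1)_s=-2\vp\vp_su$ shows that near a pole $p$,
\[
R=R(p)-(n-1)(n+2)\,u(p)\,s^2+O(s^4).\qedhere
\]
\end{proof}

In particular, $R\leq n(n-1)K_1$ on every model. Hence
\begin{equation}\label{Radius}
\vp^2\leq n(n-1)\rho^2,\qquad\text{and}\qquad
\partial_t\vp^2=-2\vp^2\big(K_0+(n-2)K_1\big)<0\quad\text{off the poles}.
\end{equation}

Next we measure the distance from being round. Let $\Rmo$ be the curvature tensor
minus its constant curvature part. For a point $y$ of a model or of $\M^g$, let
$N$ be the component of its slice, and put
\[
I(y)=\int_N|\Rmo|^2R^{\frac n2-2}\,d\mu\in[0,\infty].
\]
This is scale invariant, and lower semicontinuous under smooth pointed
convergence. Fix $I_0>0$ smaller than its values on the cylinder and the Bryant
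soliton. Then $\mc K\cap\{I\leq I_0\}$ is compact and consists of closed
manifolds. These therefore have bounded diameter, and they approach the round
sphere as $I\to0$. By the same semicontinuity, if $\ve$ is small and
$g\in\mc P_\ve$, then every point with $\rho\leq10$ and $I\leq I_0$ lies on a
closed component that is contained in its canonical neighborhood.

Let $14\delta<I_0$. Fix a smooth nondecreasing function $\theta$ with
$\theta(x)=x$ for $x\leq12\delta$ and $\theta(x)=13\delta$ for $x\geq14\delta$,
and put
\[
e=\theta(I).
\]
Near a point with $I\leq I_0$, we are integrating over a smooth family of closed
manifolds. Near any other point, $e$ is constant. So $e$ is smooth on models and
on $\{\rho<10\}\subset\M^g$, and it is continuous under smooth pointed
convergence.

Fix a smooth nondecreasing function $\chi$ equal to $0$ on $(-\infty,0]$ and to
$1$ on $[1,\infty)$. Put $\chi_m=\chi(e/\delta-m)$, so that $\chi_m=0$ for
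$e\leq m\delta$ and $\chi_m=1$ for $e\geq(m+1)\delta$. On a model, define
\begin{equation}\label{Scale}
\sigma_0^2=(1-\chi_6)\,\langle\rho^2\rangle_N
+\chi_6\,\big(\langle\rho^2\rangle_L+\delta\vp^2\big),
\end{equation}
where the brackets denote averages over the component $N$ and over the orbit $L$
through the point.

\begin{lemma}\label{Monotone}
If $\delta$ is small, then on every model $|\sigma_0/\rho-1|\leq1/20$. Moreover,
$\partial_t\sigma_0^2<0$, except possibly at the poles of models with
$e>12\delta$.
\end{lemma}

\begin{proof}
If $e>12\delta$, then $\sigma_0^2=\rho^2+\delta\vp^2$ at nearby times. Both
assertions follow from \eqref{Radius} and $\partial_tR\geq0$.

Suppose that $e\leq12\delta$, and scale so that $R=1$ at some point. These models
have uniformly bounded diameter and geometry, and the constants below do not
depend on $\delta$. Since $\|\Rmo\|_{L^2}=O(\delta^{1/2})$, interpolation with a
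high derivative gives $\|\Rmo\|_{C^2}=O(\delta^{2/5})$. By the contracted Bianchi
identity, $\|R-1\|_{C^2}=O(\delta^{2/5})$. The evolution equations for curvature
then give
\[
\partial_t\rho^2=-\tfrac2n+O(\delta^{2/5}),\qquad
\partial_t\Rmo=O(\delta^{2/5}),\qquad
\partial_te=O(\delta^{4/5}).
\]
Write $\sigma_0^2=\langle\rho^2\rangle_N+\chi_6D$, where
$D=\rho^2-\langle\rho^2\rangle_N+\delta\vp^2$. Both $D$ and $\partial_tD$ are
$O(\delta^{2/5})$, while $\partial_t\chi_6=O(\delta^{-1/5})$. Hence
$\sigma_0^2=\rho^2+O(\delta^{2/5})$ and
$\partial_t\sigma_0^2=-\frac2n+O(\delta^{1/5})$.
\end{proof}

\section{Rounding the high-curvature region}\label{ProofRounding}

We need a canonical way to round an almost round metric. Let $h$ be a metric on a
closed $m$-manifold $\Sigma$ that is, up to scaling and diffeomorphism, close to
the unit sphere in a sufficiently high $C^\ell$ norm. The first $m+1$ nonzero
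eigenvalues of its Laplacian are separated from the rest of the spectrum. Let $W$
be the span of their eigenfunctions, with the $L^2$ inner product. The evaluation
map $\Sigma\to W^*$ is close to a multiple of the standard embedding, so its
radial projection to the unit sphere is a diffeomorphism. Let $Q(h)$ be the
pullback of the metric of that sphere. Then $Q$ is scale invariant, commutes with
diffeomorphisms, and depends smoothly on $h$. If $h$ has constant curvature, then
$Q(h)$ is a multiple of $h$.

\begin{proof}[Proof of Lemma~\ref{Rounding}]
Fix $\delta$ as in Lemma~\ref{Monotone}, and so small that the models with
$e\leq9\delta$ lie in the interior of the domain of $Q$. We choose $\ve$ last.
All constructions are made near points with $\rho<6$.

Each object below is determined uniquely by the geometry within a bounded
multiple of $\rho$. It is obtained from exponential maps, the implicit function
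theorem, integrals, the operator $Q$, and fixed cutoff functions. So it is
natural, smooth in spacetime, and continuous under smooth pointed convergence. In
particular, it is continuous in $g$.

The same continuity allows comparison with the models. Suppose that $\ve_i\to0$,
and that $y_i$ are points with $\rho<6$ in flows starting in $\mc P_{\ve_i}$.
After rescaling by $R(y_i)$ and passing to a subsequence, the slices converge to
an element of $\mc K$. By the Ricci flow equation, the time derivatives of the
metrics converge as well. Hence each scale-covariant object below converges, with
its space and time derivatives, to the corresponding object on the model. We use
the word \emph{close} for an error that tends to zero with $\ve$ in this sense.

\smallskip\noindent\emph{Step 1: Tips.}
The set $\mc K\cap\{e\geq\delta/2\}$ is compact and contains no round sphere, so
Lemma~\ref{Nondegenerate} holds uniformly on it. Choose $b>0$ so that on these
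models the balls $B(p,4b\rho(p))$ about the poles are disjoint and lie within the
injectivity radius. We also require that on these balls, in normal coordinates,
$-R$ and $\rho^2+\delta\vp^2$ have positive definite Hessians, and that
$\rho^2+\delta\vp^2\leq\frac54\rho^2(p)$. On these models, $\Rmo$ vanishes only at
the poles. So there is $\xi>0$ such that every point with $|\Rmo|\leq2\xi R$ lies
within distance $b\rho(p)$ of a pole $p$.

In $\M^g\cap\{e>\delta\}$, define a \emph{tip} to be a critical point of $R$ on a
slice at which $|\Rmo|\leq\xi R$. In a canonical neighborhood, there is exactly
one tip close to each pole, and there are no others. Tips are nondegenerate
critical points and satisfy $|\Rmo|<\xi R/2$. So they form a closed union of
smooth curves transverse to the slices.

For a tip $p$, let $\bar g$ be the average of $g$ over the orthogonal group of the
tangent space at $p$, taken in normal coordinates. Put
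\[
g'=\bar g+\chi\Big(\frac{d(p,\cdot)}{b\rho(p)}-2\Big)(g-\bar g)
\]
near $p$, and $g'=g$ elsewhere. Then $g'$ is close to $g$, and is rotationally
symmetric on $B(p,2b\rho(p))$.

\smallskip\noindent\emph{Step 2: Leaves.}
We use constant mean curvature spheres, as Hamilton does on necks \cite{Ham}. On
an orbit of a model, the Jacobi operator acts on spherical harmonics of degree
$\ell$ with eigenvalue
\[
-\frac{\ell(\ell+n-2)}{\vp^2}+(n-1)\Big(\frac{\vp_s^2}{\vp^2}+K_0\Big).
\]
For $\ell\geq1$, this is at most $(n-1)(K_0-K_1)$. Consider orbits at distance at
least $b\rho(p)/2$ from every pole $p$, in models with $e\geq\delta/2$. On these,
$\vp/\rho$ and $(K_1-K_0)/R$ are bounded below, so the Jacobi operator is
uniformly invertible on functions of mean zero. By the implicit function theorem,
each such orbit in a canonical neighborhood has a unique $C^{2,\alpha}$-small
normal graph of mean zero with constant mean curvature for $g'$. These graphs
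depend smoothly on the orbit and on time. They form a foliation close to the
foliation by orbits.

This foliation does not depend on the canonical neighborhood. Indeed, on the
model, the normal to the orbits spans the eigenline of the lowest Ricci
eigenvalue, and the gap $(n-2)(K_1-K_0)$ is bounded below. So the orbits of two
overlapping canonical neighborhoods have close normal fields. A leaf obtained
from one is then a small graph over an orbit of the other, and we can choose that
orbit so that the graph has mean zero. Uniqueness now applies.

For the same reason, the geodesic spheres about a tip $p$ with radii between
$b\rho(p)$ and $2b\rho(p)$ are leaves. We complete the foliation with the smaller
geodesic spheres. On each leaf $L$, put $q=Q(g'|_L)$, and define $\vp$ by
requiring that $\vp^2q$ and $g'|_L$ have the same volume. This gives a spherical
structure on the region $e>\delta$.

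\smallskip\noindent\emph{Step 3: A symmetric metric and an adapted field.}
Along each leaf, consider the adapted fields tangent to the slice. Let $V$ be the
one nearest in $L^2(g')$ to a unit normal of the leaf. It is close to that normal
and is defined up to sign. Let $g_{\mr{sym}}$ be the metric that induces $\vp^2q$
on the leaves and has unit normal $V$. Then $[g_{\mr{sym}}]$ is compatible, and
$g_{\mr{sym}}$ is close to $g$. On $B(p,2b\rho(p))$ we have $g_{\mr{sym}}=g'$, so
$g_{\mr{sym}}$ is smooth at the tips.

Similarly, among the adapted fields $Y$ along a leaf with $Y\ft=1$, let
$T_{\mr{sym}}$ minimize the $L^2(g')$ norm of $Y-\partial_t$. On a model,
$T_{\mr{sym}}=\partial_t$. To examine $T_{\mr{sym}}$ near a curve of tips, use
coordinates $(t,v)$, where $v$ gives normal coordinates for a smooth family of
orthonormal frames along the curve. Write $\partial_t=\partial/\partial t+Z(t,v)$,
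where $\partial/\partial t$ is the coordinate field. Then
$T_{\mr{sym}}=\partial/\partial t+\alpha v+\Omega v$, where
\[
\alpha=\frac{1}{|v|^2}\big\langle Z\cdot v\big\rangle_L,\qquad
\Omega=\frac{n}{2|v|^2}\big\langle Zv^{\top}-vZ^{\top}\big\rangle_L.
\]
Both averages are smooth even functions of $|v|$ that vanish at $0$. So $\alpha$
and $\Omega$ are smooth in $(t,v)$, and depend continuously on $Z$. Thus
$T_{\mr{sym}}$ extends smoothly across the curves of tips and is tangent to them.

\smallskip\noindent\emph{Step 4: Definition of the data.}
Define $\sigma_0$ by \eqref{Scale}, where $L$ is now the leaf through the point
and averages over $L$ use $q$. Near a tip, $\langle\rho^2\rangle_L$ is an average
over the orthogonal group in normal coordinates, so $\sigma_0$ is smooth. Put
\begin{align*}
\hat g&=g+\chi_2\,(g_{\mr{sym}}-g),&
k&=(1-\chi_6)\,Q(\hat g)+\chi_6\,g_{\mr{sym}},\\
T_0&=\partial_t+\chi_2\,(T_{\mr{sym}}-\partial_t),&
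T&=T_0+\chi(\rho-4)\,(\partial_t-T_0),
\end{align*}
and $\sigma=\sigma_0+\chi(\rho-4)(\rho-\sigma_0)$. Here $Q$ is applied to the whole
component, which is closed and almost round wherever $\chi_6\neq1$. Each term is
defined on a neighborhood of the support of its coefficient. The function
$\sigma$ and the field $T$ extend to all of $\M^g$, as $\rho$ and $\partial_t$
where $\rho\geq5$.

By Lemma~\ref{Monotone}, $|\sigma/\rho-1|\leq1/10$ for small $\ve$. So
$\rho<4$ on $U$, and there $\sigma=\sigma_0$ and $T=T_0$. Also, $U$ contains
every leaf that it meets, and every component with $e<6\delta$ that it meets.

For a tip $p$ with $e(p)>7\delta$ and $\sigma(p)<2$, the metric $k$ equals $g'$ on
$B(p,2b\rho(p))$ and is rotationally symmetric there. Let $\zeta_p$ be the unique
rotation-equivariant conformal diffeomorphism from $\bar B_3$ onto
$\bar B(p,b\rho(p))$ whose derivative at $0$ is a positive multiple of the
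identity. By the choice of $b$, its image lies in $U$.

\smallskip\noindent\emph{Step 5: Verification.}
Properties (R1) and (R5) follow from the definitions. In (R2), only the
compatibility of $[k]$ on a component with $3\delta<e<7\delta$ needs comment. Such
a component is closed and has two tips, and $\hat g=g_{\mr{sym}}$ on it. The flow
of $V$ identifies its leaves isometrically with respect to $q$. So $g_{\mr{sym}}$
is invariant under a smooth $\mr O(n)$-action whose orbits are the leaves and
tips. Since $Q$ commutes with diffeomorphisms, $k$ is invariant too. Hence $k$
induces a constant multiple of $q$ on each leaf, and its unit normal along that
leaf is a constant multiple of $V$. So $[k]$ is compatible.

For (R3), note that $\sigma^2$ is radial in normal coordinates about $p$. It is
$C^2$-close to its model, so it has positive definite Hessian, and it increases
strictly with the radius. By compactness, there is $\gamma\in(0,1/10]$ such that
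$\sigma_0(\zeta_p(z))\geq(1+5\gamma)\sigma_0(p)$ for $|z|=1$ on all models with
$e\geq7\delta$. For small $\ve$, this gives (R3).

The quantities $T\sigma_0^2$ and $\sigma_0^2\,Te$ are scale invariant, and are
close to their values on $\mc K$. This gives the upper bound in (R4). Suppose that
no choice of $\beta$ and $\ve$ gives the other assertion. Then there are
$\ve_i\to0$ and nonexceptional points $y_i$ with $\sigma(y_i)<2$ and
$T\sigma^2(y_i)>-1/i$. In a limit model, $T=\partial_t$, and
$\partial_t\sigma_0^2\geq0$ at the base point. By Lemma~\ref{Monotone}, the base
point is a pole and $e>12\delta$. So there are tips $p_i$ with $e(p_i)>10\delta$
whose rescaled distance from $y_i$ tends to zero. Then $y_i$ is exceptional for
large $i$, a contradiction.
\end{proof}

\section{Straightening a flat structure on a ball}\label{ProofBall}

\begin{proof}[Proof of Lemma~\ref{Ball}]
A structure $c\in\mc C$ has a developing map $d:\bar B_3\to\R^n\cup\{\infty\}$,
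which is unique up to M\"obius transformations. We normalize it by three
conditions: $d(0)=0$; the derivative $Dd(0)$ is symmetric and positive definite
with determinant $1$; and $\det Dd$ has a critical point at $0$. The second
condition fixes the rotation and dilation, by polar decomposition. The third
fixes the remaining freedom, since the special conformal transformation with
parameter $w\in\R^n$ adds $2n\langle w,Dd(0)\,\cdot\,\rangle$ to the differential
of $\log\det Dd$ at $0$. So $d$ depends continuously and $\mr O(n)$-equivariantly
on $c$. If $c$ is Euclidean on $B_s$, then $d$ is the identity on $B_s$.

For $0\leq u\leq1$, put $d_u=(1-u)\,\mr{id}+u\,d$ near the origin. Each
$Dd_u(0)$ is positive definite. So there is $a\in(0,1)$ such that every $d_u$
embeds $B_a$ into $B_1$, and then $a'\in(0,1)$ such that
$B_{a'}\subset d(B_{a/2})$. All sufficiently small values of $a$, and then of
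$a'$, work locally uniformly in $c$. Using a partition of unity on $\mc C$ and
averaging over $\mr O(n)$, we choose $a$ and $a'$ to be continuous invariant
functions of $c$.

Define a vector field $Y_u$ by
\[
Y_u(d_u(x))=\Big(1-\chi\Big(\frac{4|x|}{a}-2\Big)\Big)\big(d(x)-x\big),
\qquad x\in B_a,
\]
and by $Y_u=0$ outside $d_u(B_a)$. It generates an isotopy $\Psi_u$, supported in
$B_1$, with $\Psi_u=d_u$ on $B_{a/2}$. So $(\Psi_1)_*c$ is Euclidean on $B_{a'}$.
If $c$ is Euclidean on $B_s$, then $d_u$ is the identity on $B_s\cap B_a$. Since
$d_u$ is injective on $B_a$, it follows that $Y_u=0$ on $B_s$. So $\Psi_u$ is the
identity on $B_s$.

Let $G_v$ be the flow of the field $-(1-\chi(|x|-1))\,x$. It is the identity
outside $B_2$, and for $v\geq0$ it acts on $B_1$ as the dilation
$x\mapsto\exp(-v)\,x$. Put
\[
H_\omega c=G_v^*(\Psi_u)_*c,\qquad
u=\min\{2\omega,1\},\qquad v=\max\{2\omega-1,0\}\,\log(1/a').
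\]
This is continuous and equivariant, and (i) is clear. When $\omega=1$, the map
$G_v$ sends $B_1$ conformally onto $B_{a'}$, which gives (ii). For $s\leq1$, every
$G_v$ with $v\geq0$ sends $B_s$ conformally into itself, which gives (iii).
\end{proof}

\end{document}
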